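\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\GG}{\mathbf G}
\newcommand{\MM}{\mathbf M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the Ceresa cycle of CM curves of genus three}
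\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Apart from hyperelliptic curves and Picard curves, only finitely many genus three curves with simple CM jacobian have a Ceresa cycle of finite order modulo algebraic equivalence. The same holds in every simple isogeny class over $\Qb$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus three, embedded in its jacobian $J$. The Ceresa cycle $C-[-1]_*C$ is homologically trivial. Its class $\kappa(C)$ modulo algebraic equivalence is independent of the base point of the embedding. G.~Ceresa \cite{ce} proved that $\kappa(C)$ is non-trivial for very general $C$. His argument does not say what happens for curves over $\Qb$.

The first examples over $\Qb$ were curves with complex multiplication (CM). For the Fermat quartic, B.~Harris \cite{ha} showed that $\kappa(C)\ne0$, and S.~Bloch \cite{bl2} that $\kappa(C)$ has infinite order. Further examples, including the Klein quartic, are treated in \cite{bst} \cite{ki}. In the other direction, $\kappa(C)$ vanishes if $C$ is hyperelliptic. A.~Beauville and C.~Schoen \cite{bs} found a non-hyperelliptic CM curve for which $\kappa(C)$ has finite order. J.~Laga and A.~Shnidman \cite{ls} then proved that this is so for every \emph{Picard curve}, that is, every smooth quartic $y^3=f(x)$ with $\deg f=4$.

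Much is now known for rational equivalence. Z.~Gao and S.~Zhang \cite{gz} prove a Northcott property for the height of the Ceresa cycle on a dense open subset of the moduli space. The positive dimensional part of the torsion locus of the Abel--Jacobi invariant is studied in \cite{de} \cite{hain} \cite{kt}. These results pass to algebraic equivalence for Hodge generic curves. Recently A.~Shnidman and N.~Sweeting \cite{ss} showed that $\kappa(C)$ has infinite order for a positive proportion of the plane quartics over a given number field, and for a density one subset of those with an action of $S_4$.

These results leave open for which CM curves $\kappa(C)$ has finite order. CM curves have fields of definition of unbounded degree. Moreover, the primitive intermediate jacobian of a CM abelian threefold always has a non-zero algebraic part, so that a positive height or a non-torsion Abel--Jacobi invariant does not rule out algebraic triviality. For simple jacobians we answer the question up to finitely many exceptions.

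\begin{bigthm}\label{A}
For all but finitely many genus three curves $C$ with simple CM jacobian, the class $\kappa(C)$ has finite order if and only if $C$ is hyperelliptic or a Picard curve.
\end{bigthm}

This is a special case of the next result, which also covers non-simple jacobians and arbitrary isogeny classes. Let $M_3$ be the coarse moduli space of genus three curves.

\begin{bigthm}\label{B}
There is a Zariski closed subset $Y\subset M_3$ of dimension at most one, consisting of curves whose jacobian has a non-commutative endomorphism ring, with the following property. Let $\Sigma\subset M_3(\Qb)$ be either
\begin{itemize}
\item[(i)] the set of all curves with CM jacobian, or
\item[(ii)] the set of curves whose jacobian is isogenous to a given abelian threefold $A$ over $\Qb$.
\end{itemize}
Then for all but finitely many $C\in\Sigma\setminus Y$, the class $\kappa(C)$ has finite order if and only if $C$ is hyperelliptic or a Picard curve.
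\end{bigthm}

In particular, the CM curves for which $\kappa(C)$ has finite order are not Zariski dense in $M_3$. We know of no earlier proof even of this consequence. We do not determine $Y$, and our finiteness statements are not effective.

The proof studies the period used by Harris: the integral $w$ of the holomorphic $3$-form of $J$ over a chain bounding the Ceresa cycle. If $\kappa(C)$ has finite order, then $w$ is a rational combination of the periods of that form. Homotheties in the Galois image bound the denominator of this combination uniformly on $\Sigma$. This use of homotheties goes back to S.~Lang's approach to the Manin--Mumford conjecture, and occurs for $\ell$-adic Ceresa classes in \cite{ss}. We then follow the strategy of J.~Pila and U.~Zannier, as applied to CM points in \cite{pt} \cite{ts} and to isogeny classes in \cite{orr}. Together with the mixed Ax--Schanuel theorem, it reduces Theorem \ref{B} to the classification of certain totally geodesic families, which we call exceptional.

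Most candidates are excluded by the theorem of A.~Collino and G.~Pirola \cite{cp} on the infinitesimal invariant of the Ceresa cycle. This leaves some curves, and infinitely many Picard modular surfaces. On an exceptional Picard modular surface we compute an intersection number in two ways and compare the result with the class of the hyperelliptic divisor. Such a comparison was made for the height of the Gross--Schoen cycle by K.~Yamaki \cite{ya} and R.~de Jong \cite{dj}, starting from Zhang's formulae \cite{zh}. Here it forces the surface to miss the hyperelliptic locus, and from this we recover the equation $y^3=f(x)$.

Sections \ref{sec:nf} and \ref{sec:pot} introduce the Ceresa normal function and the function $w$. Exceptional subvarieties are defined in Section \ref{sec:exc}. Section \ref{sec:hom} contains the bound on denominators, and Section \ref{sec:ct} the intersection computation. The theorems are proved in Sections \ref{sec:main}--\ref{sec:class}.

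\section{The Ceresa normal function}\label{sec:nf}

We refer to \cite{hain} for background on this section. Let $S$ be the moduli space of non-hyperelliptic genus three curves with symplectic level $3$ structure. Let $\cA$ be the moduli space of principally polarized abelian threefolds with such a structure. Both are smooth varieties over $\Q(\mu_3)$, and the Torelli map $S\to\cA$ is an \'etale double cover of an open subset.

For a curve $C$ we write
\[
H=H^1(J,\Z),\qquad V=\textstyle\bigwedge^3H=H^3(J,\Z),\qquad E=H^{1,0}\subset H_\C .
\]
The same letters denote the corresponding local systems and vector bundle in a family. Let $\theta\in\bigwedge^2H$ be the polarization and $\pair{\ ,\ }$ the cup product on $V$. The intermediate jacobian of $J$ is $V_\C/(F^2+V)=V_\R/V$.

To avoid base points we use the map $j\colon C\to J$ given by $p\mapsto4p-K_C$. Put
\[
Z_C=j_*C-[-1]_*j_*C,\qquad \nu(C)=\AJ(Z_C).
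\]
Modulo algebraic equivalence $Z_C$ equals $[4]_*\kappa(C)$. Modulo the intermediate jacobian of $\theta\wedge H$, the invariant $\nu(C)$ is $64$ times that of the Ceresa cycle. By Riemann's theorem the pullback along $j$ of a symmetric theta divisor equals $12K_C$ up to torsion. Hence $\theta\wedge\nu(C)$ is torsion, that is, $\nu$ is primitive up to torsion.

The points $\nu(C)$ form an admissible normal function on $S$. It changes sign under the involution of $S$ over $\cA$, and it extends holomorphically over deformation spaces of curves of compact type.

A \emph{chart} is a simply connected open set $\cU\subset S(\C)$ with two additional data. The first is a holomorphic lift $\tilde\nu$ of $\nu$ to $V_\C/F^2$. The second is a flat symplectic basis $a_1,a_2,a_3,b_1,b_2,b_3$ of $H_\C$ for which $E$ has a frame
\[
\omega_i=a_i+\sum_j\tau_{ij}b_j \qquad (i=1,2,3).
\]
The entries of the symmetric matrix $\tau$ are local coordinates on $\cU$. We call the chart \emph{integral} if the basis is a basis of $H$. Then $\tau$ is the usual period matrix, and $\tilde\nu$ has a unique real representative $\beta\colon\cU\to V_\R=\R^{20}$.

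Throughout, \emph{definable} refers to the structure $\R_{\mathrm{an},\exp}$.

\begin{prop}\label{charts}
There are finitely many definable integral charts $\cU_i$ on which $\tau$ and $\beta$ are definable and $\beta$ is bounded, such that each $p\in S(\C)$ lies in some $\cU_i$ for which $\tau(p)$ is in Siegel's fundamental domain.
\end{prop}

\begin{proof}
Cover $S$ by finitely many sectors in punctured polydisks. Apply \cite[Propositions 5.2 and 5.3]{bbkt} to $H$ and to the variation of mixed Hodge structures defined by $\nu$. On each sector $\tau$ and $\beta$ are definable, the image of $\tau$ meets only finitely many translates of the fundamental domain, and $\beta$ is bounded; for the last point see also \cite{bp}. Now take each sector with finitely many bases.
\end{proof}

\section{The potential}\label{sec:pot}

On a chart we put
\[
\Omega=\omega_1\wedge\omega_2\wedge\omega_3,\qquad w=\pair{\tilde\nu,\Omega}.
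\]
Following H.~Deng \cite{de} we call $w$ the \emph{potential}. For $x\in\C^3$ let $\partial_x=\sum_{i\le j}x_ix_j\,\partial/\partial\tau_{ij}$ be the derivative in the direction of the matrix $xx^t$. Define
\[
\Phi(x)=\partial_x^2w .
\]
We have $\partial_x^2\Omega=0$. By Griffiths transversality it follows that $\Phi(x)=\pair{\partial_x\tilde\nu,\partial_x\Omega}$, which is the infinitesimal invariant of $\nu$. Thus, upon identifying $x_i$ with $\omega_i$, the quartic form $\Phi$ is a section of $\Sym^4E\otimes(\det E)^{-1}$ on $S$, independent of the chart.

\begin{thm}[Collino, Pirola \cite{cp}; see also {\cite[Theorem 2]{hain}}]\label{CP}
At every point of $S$ the form $\Phi$ is non-zero, and $\Phi=0$ is the equation of the canonical model of the curve.
\end{thm}

The next lemma uses the adjoint form of \cite{cp} and the argument of Castelnuovo and de Franchis.

\begin{lem}\label{lines}
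Let $x\ne0$. On no germ of a line $\tau=\tau_0+sxx^t$ in a chart is $w$ a polynomial of degree at most one in $s$.
\end{lem}

\begin{proof}
Suppose otherwise, and let $\mathcal C$ be the total space of the curves $C_s$ over a small disk. By Theorem \ref{CP} each $C_s$ has a point $p_s$ with canonical image $x$. The differentials vanishing at $p_s$ are the $\sum c_i\omega_i$ with $\sum c_ix_i=0$. Their cohomology classes do not depend on $s$. Let $\eta_1,\eta_2$ be a basis of them with constant coefficients.

Since the periods of $\eta_i$ are constant, $\phi_i=d\int_{p_s}\eta_i$ is a closed holomorphic $1$-form on $\mathcal C$. It vanishes at every point $p_s$. Write $\phi_1\wedge\phi_2=\sigma\wedge ds$ with $\sigma$ a relative differential. Then $\sigma$ vanishes at $p_s$, so it is a combination of $\eta_1,\eta_2$ with coefficients holomorphic in $s$. After adding suitable forms $e_i(s)\,ds$ to the $\phi_i$ we may therefore assume that $\phi_1\wedge\phi_2=0$.

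Write $\phi_2=h\phi_1$. On $C_s$ the function $h$ is the projection from $p_s$, and has degree three. As both forms are closed, we have $\phi_1=g\,dh$, where $g$ is locally a function of $h$ alone. So the subfield $\C(h,g)$ of $\C(C_s)$ is independent of $s$ up to isomorphism. It is not $\C(h)$, because $g\,dh$ is a non-zero holomorphic differential on $C_s$. Hence it equals $\C(C_s)$. The curves $C_s$ are then all isomorphic, which is absurd.
\end{proof}

We also need the behavior of $\Phi$ near a stable curve $C_0=C_1\cup C_2$, where $C_i$ is smooth of genus $i$ and the node is not a Weierstrass point of $C_2$. Choose a symplectic basis of $H^1(C_0,\C)$ such that $a_1,a_2,a_3$ span $E$ and $a_1,b_1$ span $H^1(C_1,\C)$.

By Fay's formula \cite[Chapter III]{fay}, the derivative of $(\tau_{12},\tau_{13})$ with respect to the smoothing parameter is a non-zero vector representing the canonical image of the node on $C_2$. The canonical map of $C_2$ is \'etale at that point. Hence the period map identifies the deformation space of $C_0$ with an open set in the blow-up of $\tau$-space along $\tau_{12}=\tau_{13}=0$. Put $t=\tau_{13}$ and $u=\tau_{12}/\tau_{13}$, and assume that $C_0$ lies at $t=u=0$. Then $t$ is a smoothing parameter for the node.

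\begin{lem}\label{tail}
Near $C_0$ we have $\Phi=\phi\, t^{-1}x_1^2(x_2-ux_3)^2+\Phi'$ with $\phi$ and $\Phi'$ holomorphic. The coefficient of $x_3^4$ in $\Phi$ is divisible by $t$.
\end{lem}

\begin{proof}
The potential is holomorphic near $C_0$. The involution $\iota$ of $C_1$ acts on the deformation space by $t\mapsto-t$, fixing the other coordinates. It preserves $\nu$ and changes the sign of $\Omega$. So $w+\iota^*w=\pair{v,\Omega}$ for some $v\in V$. This function is killed by $\partial_x^2$. We may therefore replace $w$ by its odd part $tg$, where $g$ is holomorphic. Now
\[
\partial_x=x_1x_3\,\partial_t+t^{-1}x_1(x_2-ux_3)\,\partial_u+\partial',
\]
where $\partial'$ involves only $\tau_{11},\tau_{22},\tau_{23},\tau_{33}$. Applying this operator twice to $tg$ gives the first assertion, with $\phi=\partial_u^2g$. The coefficient of $x_3^4$ is $t\,\partial^2g/\partial\tau_{33}^2$.
\end{proof}

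\section{Exceptional subvarieties}\label{sec:exc}

Consider the variety of pairs $(E,n)$, with $E\subset H_\C$ lagrangian and $n\in V_\C/F^2$ for the filtration defined by $E$. The group $V\rtimes\mathrm{Sp}(H)$ acts on it. The pair $(E,\tilde\nu)$ is the period map of an admissible graded-polarized variation of mixed Hodge structures on $S$, namely the sum of $H(1)$ and the extension of $\Z$ by $V(2)$ given by $\nu$.

Let $T\subset S$ be an irreducible closed subvariety over $\C$. Let $\GG_T\subset V_\Q\rtimes\mathrm{Sp}(H_\Q)$ be the connected algebraic monodromy group of this variation on the smooth locus $T^{\mathrm{sm}}$. We have an exact sequence
\[
1\to U_T\to\GG_T\to\MM_T\to1,\qquad U_T\subset V_\Q,\quad \MM_T\subset\mathrm{Sp}(H_\Q).
\]
Let $\mm_T$ be the Lie algebra of $\MM_T$. We recall some standard facts; see \cite{an} \cite{gk}.

The group $\MM_T$ is semisimple. It has no $\Q$-simple factor with compact real points, since the monodromy is integral. At each point of $T^{\mathrm{sm}}$ the Lie algebras of $\GG_T$ and $\MM_T$ are mixed Hodge substructures. The period map sends the universal cover of $T^{\mathrm{sm}}$ into a single orbit $\check D_T$ of $\GG_T(\C)$. This orbit lies over an orbit $Q_T$ of $\MM_T(\C)$ in the lagrangian grassmannian, and $Q_T$ is a flag variety with tangent space $\mm_T^{-1,1}$. Since $\tau$ is an immersion, $\dim T\le\dim Q_T$. The map $F^0\mathrm{Lie}\,\GG_T\to F^0\mm_T$ is surjective and parabolic subgroups are connected. Hence the fibers of $\check D_T\to Q_T$ are the orbits of $U_T(\C)$.

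As $\MM_T$ is reductive, $U_T$ is the smallest $\MM_T$-stable subspace of $V_\Q$ modulo which the cohomology class of $\nu$ vanishes on a finite cover of $T^{\mathrm{sm}}$. In particular $U_T$ consists of primitive vectors.

We call $T$ \emph{exceptional} if $\dim T=\dim Q_T>0$, and $U_T$ is orthogonal to $\bigwedge^3E$ for one, hence all, $E\in Q_T$.

\begin{thm}[Ax--Schanuel; Chiu \cite{ch}, Gao and Klingler \cite{gk}]\label{AS}
Let $\Delta$ be an irreducible analytic germ in $T^{\mathrm{sm}}$ which is Zariski dense in $T$. The Zariski closure in $T\times\check D_T$ of the graph of the period map over $\Delta$ has dimension at least $\dim\Delta+\dim\check D_T$.
\end{thm}

\begin{prop}\label{AL}
Let $\Delta$ be an irreducible germ of a holomorphic curve in a chart, such that $(\tau,w)(\Delta)$ lies in an algebraic curve. Then the Zariski closure $T$ of $\Delta$ in $S$ is exceptional.
\end{prop}

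\begin{proof}
Moving along $\Delta$, we may assume that $\Delta\subset T^{\mathrm{sm}}$. Let $\Lambda\subset Q_T$ be the Zariski closure of the image of $\Delta$. It is a curve. The graph over $\Delta$ lies in the irreducible variety $T\times\check D_T|_\Lambda$, whose dimension is
\[
1+\dim\check D_T+(\dim T-\dim Q_T)\le1+\dim\check D_T .
\]
By Theorem \ref{AS} we have $\dim T=\dim Q_T$, and the graph is dense in this variety. So the function $\pair{n,\Omega}$ takes only finitely many values on a general fiber of $\check D_T|_\Lambda\to\Lambda$. The fiber is stable under translation by $U_T(\C)$. Hence $\pair{U_T,\Omega}=0$.
\end{proof}

Let $p\in S(\C)$, and let $\xi\ne0$ be an element of $\mathfrak{sp}(H_\C)$ of type $(-1,1)$ at $p$. Let $\Delta_\xi$ be the germ at $p$ of the curve along which $E=\exp(s\xi)E_p$. On it we put $w_\xi(s)=\pair{\tilde\nu,\exp(s\xi)\Omega_p}$. In a chart where the $a_i$ span $E_p$ and the $b_i$ span $\overline{E}_p$, the germ $\Delta_\xi$ is the line $\tau=s\xi$, and $w_\xi$ is the potential on that line.

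\begin{lem}\label{poly}
Let $T$ be exceptional, let $p\in T^{\mathrm{sm}}$, and let $0\ne\xi\in\mm_T^{-1,1}$. Then $\Delta_\xi\subset T$, and $w_\xi$ is a polynomial of degree at most the rank of $\xi$. This rank is at least two.
\end{lem}

\begin{proof}
Near $p$ the variety $T$ is identified with an open set in $Q_T$, so $\Delta_\xi\subset T$. The section $\pair{n,\cdot}$ of $(\det E)^{-1}$ on $\check D_T$ is invariant under $U_T(\C)$, and thus descends to a regular section on $Q_T$. The map $s\mapsto\exp(s\xi)E_p$ extends to a morphism $\mathbb P^1\to Q_T$, along which $(\det E)^{-1}$ has degree equal to the rank of $\xi$. This proves the second assertion. The last one follows from Lemma \ref{lines}.
\end{proof}

\section{Homotheties}\label{sec:hom}

From now on $\Sigma$ denotes the preimage in $S(\Qb)$ of one of the sets in Theorem \ref{B}. In case (i) put $k=\Q(\mu_3)$. In case (ii) we may assume that $A$ is principally polarized. We then let $k$ be a number field over which $A$, its polarization, its endomorphisms and its $3$-torsion points are defined. For $p\in\Sigma$ the curve $C_p$ and its jacobian $J_p$ are defined over $k(p)$.

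\begin{lem}\label{homothety}
There is an integer $c\ge1$ with the following property. For all $p\in\Sigma$ and $u\in\hat\Z^\times$, some element of $\Gal(\Qb/k(p))$ acts on the torsion points of $J_p$ as multiplication by $u^c$.
\end{lem}

\begin{proof}
It suffices to find such elements fixing the image of $p$ in $\cA$, since their squares fix $p$.

In case (i) the reflex field of $J_p$ is a CM field of degree $2r\le8$, and the reflex norm of a rational id\`ele is its $r$-th power. Apply the main theorem of complex multiplication to the id\`ele $u^{\pm24/r}$. We get a Galois element $\sigma$ and an isomorphism $\alpha\colon J_p\to\sigma J_p$ of polarized abelian varieties, with $\sigma(x)=\alpha(u^{24}x)$ for all torsion points $x$. As $u^{24}\equiv1\bmod3$, the element $\sigma$ fixes the image of $p$ in $\cA$ and acts as $u^{24}$.

In case (ii), a theorem of Serre \cite[Th\'eor\`eme 3]{wi} gives an even integer $c'$ such that every $u^{c'}$ is the action of some $\sigma\in\Gal(\Qb/k)$ on the torsion of $A$. Such a $\sigma$ preserves every finite subgroup of $A$. So it fixes each quotient of $A$, along with all its polarizations and level $3$ structures, and acts as $u^{c'}$ on its torsion.
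\end{proof}

For $p\in S(\C)$ let $V'_p\subset V$ be the lattice of vectors orthogonal to $\bigwedge^3E_p$.

\begin{prop}\label{order}
There is an integer $N\ge1$ such that, for all $p\in\Sigma$ for which $\kappa(C_p)$ has finite order, the image of $\nu(p)$ in $V_\R/(V+V'_{p,\R})$ is killed by $N$.
\end{prop}

\begin{proof}
Write $\AJ'$ for the Abel--Jacobi map followed by the projection to this torus. The Abel--Jacobi images of algebraically trivial cycles form a subtorus whose lattice lies in $H^{2,1}\oplus H^{1,2}$, hence in $V'_p$. So $\AJ'$ vanishes on such cycles.

A multiple of $Z=Z_{C_p}$ is algebraically trivial over $\C$, and therefore over $\Qb$. The algebraically trivial classes form a divisible subgroup of $\CH^2(J_{p,\Qb})$. Thus $Z$ is algebraically equivalent to a torsion class $z$. On homologically trivial torsion classes, the Abel--Jacobi map agrees with Bloch's Galois equivariant map to $H^3(J_{p,\Qb},\Q/\Z(2))$; see \cite[Proposition 3.7]{bl1}.

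Let $\sigma$ be as in Lemma \ref{homothety}. Its cyclotomic character is $u^{2c}$, so it acts on this cohomology group as $u^{-3c}u^{4c}=u^c$. As $\sigma Z=Z$, the class $\sigma z-z$ is algebraically trivial. Hence the torsion element $\AJ'(Z)=\AJ'(z)$ is killed by $u^c-1$ for every $u\in\hat\Z^\times$. Its order $m$ is therefore such that the exponent of $(\Z/m)^\times$ divides $c$. There are only finitely many such $m$.
\end{proof}

\section{Families of compact type}\label{sec:ct}

Let $B$ be a smooth projective complex curve, and let $f\colon X\to B$ be a relatively minimal semistable curve of genus three with $X$ smooth. Assume that the generic fiber is smooth and non-hyperelliptic, and that all fibers are of compact type. Then the jacobian $\mathcal J\to B$ is an abelian scheme, and $j$ extends to a morphism $X\to\mathcal J$.

Write $\omega=\omega_{X/B}$ and $\lambda=\deg E$, and let $\delta$ be the number of nodes in the fibers. Then $\omega^2=12\lambda-\delta$. Let $\overline{\mathcal H}$ be the closure of the hyperelliptic locus in the stack of stable curves. Its class is known \cite{hm}, and can be read off from the divisor of the modular form $\chi_{18}$ \cite[Section 9]{dj}. It gives
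\begin{equation}\label{hyp}
9\lambda-3\delta=\overline{\mathcal H}\cdot B\ge0 .
\end{equation}

Each node $e$ divides its fiber into parts of genus one and two. Let $X_e$ be the part of genus one. Then
\[
X_e^2=-1,\qquad \omega\cdot X_e=1,\qquad X_e\cdot X_{e'}=0\quad(e\ne e').
\]
The $X_e$ and the full fibers span the group of vertical divisors.

The action of multiplication by integers splits the cohomology of $\mathcal J$, with coefficients in any complex local system $\LL$ on $B$, into the groups $H^a(B,\bigwedge^bH\otimes\LL)$. The splitting respects cup products. In particular we may view $\theta$ as a class on $\mathcal J$. Put $L=\frac1{16}j^*\theta$. The following formula is well known, cf.\ \cite{zh}.

\begin{lem}\label{Lsq}
We have $L^2=\frac92\lambda-\delta$.
\end{lem}

\begin{proof}
Let $\sigma$ be a section of $f$. Then $L\cdot\sigma$ is the N\'eron--Tate height of $\sigma-\frac14\omega$ with respect to $\theta$. Put $v_e=\sigma\cdot X_e-\frac14$. The divisor $\sigma-\frac14\omega+\sum v_eX_e$ is orthogonal to all vertical divisors, and $\sigma\cdot X_e\in\{0,1\}$. Hence
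\[
L\cdot\sigma=-\tfrac12\Big(\sigma-\tfrac14\omega+\sum v_eX_e\Big)^2
=\tfrac34\,\omega\cdot\sigma-\tfrac14\sum X_e\cdot\sigma-\tfrac1{32}(\omega^2+\delta).
\]
The divisor $\sum X_e$ is compatible with base change, and every horizontal curve gives a section after a base change. So $L$ is numerically equivalent to $\frac34\omega-\frac14\sum X_e-\frac38\lambda X_b$, where $X_b$ is a fiber. Squaring gives the result.
\end{proof}

\begin{prop}\label{ineq}
Let $K\subset\End(\mathcal J)\otimes\Q$ be an imaginary quadratic field whose eigenspaces $H_+,H_-\subset H_\C$ are isotropic. Assume that the class of $\nu$ in $H^1(B,V_\C)$ lies in $H^1(B,\bigwedge^3H_+\oplus\bigwedge^3H_-)$. Then:
\begin{itemize}
\item[(a)] $\delta=3\lambda$, and no stable fiber lies in $\overline{\mathcal H}$;
\item[(b)] for each node $e$, the summand $H^1(X_e,\Q)$ of the cohomology of its fiber is stable under $K$.
\end{itemize}
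\end{prop}

\begin{proof}
Let $\LL$ be the local system of traceless endomorphisms of $H_+$, with the trace pairing. Take a local basis $\alpha_i$ of $H_+$ and the dual basis $\alpha_i'$ of $H_-$, so that $\theta=\sum\alpha_i\wedge\alpha'_i$. The traceless part of the matrix $(\alpha_i\wedge\alpha_l')$ defines a class
\[
\tilde\eta\in H^0(B,\textstyle\bigwedge^2H\otimes\LL)\subset H^2(\mathcal J,\LL).
\]
We have $\sum_{i,l}\alpha_i\alpha_l'\alpha_l\alpha_i'=-\theta^2$, whence $\tr\tilde\eta^2=-\frac43\theta^2$. So $\eta=\frac1{16}j^*\tilde\eta$ satisfies
\begin{equation}\label{first}
\int_X\tr\eta^2=-\tfrac43L^2 .
\end{equation}

We compute this number in a second way. Put $q_e=\int_{X_e}\eta$, an element of the stalk of $\LL$ at $f(e)$, and put $\eta'=\eta+\sum q_e[X_e]$. The integral of $\eta$ over a full fiber is zero. Hence $\eta'$ restricts to zero on every fiber of $f$. By the Leray spectral sequence it has an image in $H^1(B,H\otimes\LL)$.

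We claim that this image vanishes. Let $\zeta\in H^1(B,H\otimes\LL)\subset H^2(\mathcal J,\LL)$, and let $z_1$ be the component of $[j_*X]$ in $H^1(B,V_\C)$. Since $j^*\zeta$ vanishes on the fibers,
\[
\int_X\tr(\eta'\cdot j^*\zeta)=\frac1{16}\int_{\mathcal J}z_1\cdot\tr(\tilde\eta\cdot\zeta).
\]
Up to sign, $2z_1$ is the class of $\nu$. As $\bigwedge^4H_\pm=0$, our assumption gives $z_1\cdot\tilde\eta=0$. The claim follows by Poincar\'e duality on $B$.

Thus $\eta'$ comes from $H^2(B,\LL)$, and $\tr\eta'^2=0$. Expanding this equation and using \eqref{first}, we obtain
\begin{equation}\label{second}
\tfrac43L^2=\sum_e\tr q_e^2 .
\end{equation}

Let $\pi_e$ be the projector of $H_\C$ onto $H^1(X_e,\C)$. Let $P_e\in\End H_+$ be $\pi_e$ followed by the projection to $H_+$. Then $q_e=P_e-\frac13$ and $\tr P_e=1$. Both projections are orthogonal for the Hodge metric, so $P_e$ is hermitian and positive semidefinite. Hence $\tr q_e^2=\tr P_e^2-\frac13\le\frac23$. If equality holds, then $P_e$ has the eigenvalue one. In that case $H^1(X_e,\C)$ is the sum of a line in $H_+$ and its complex conjugate, and so is stable under $K$.

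By Lemma \ref{Lsq} and \eqref{second} we have $6\lambda-\frac43\delta\le\frac23\delta$, that is, $3\lambda\le\delta$. This is the reverse of \eqref{hyp}. So equality holds throughout, which proves (a) and (b).
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{sec:main}

The arithmetic half of the argument is the following statement, proved in Section \ref{sec:count}.

\begin{thm}\label{count}
All but finitely many $p\in\Sigma$ for which $\kappa(C_p)$ has finite order have a conjugate over $k$ that lies on an exceptional subvariety.
\end{thm}

The geometric half is proved in Section \ref{sec:class}.

\begin{thm}\label{class}
Only finitely many exceptional subvarieties are not contained in the locus of Picard curves. They are curves, and the jacobians that they parametrize have non-commutative endomorphism rings.
\end{thm}

Granting these, let $Y$ be the smallest closed subset of $M_3$ defined over $\Q$ that contains the images of the algebraic points of the curves in Theorem \ref{class}. Each of these curves is defined over $\Qb$ or has only finitely many algebraic points, so $\dim Y\le1$. Having a non-commutative endomorphism ring is preserved by specialization and by field automorphisms. It therefore holds at every point of $Y$.

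Both $Y$ and the Picard locus are Galois stable. By Theorem \ref{count} they contain all but finitely many of the non-hyperelliptic curves in $\Sigma$ for which $\kappa(C)$ has finite order. Conversely, $\kappa(C)$ has finite order for hyperelliptic curves, and for Picard curves by \cite{ls}. This proves Theorem \ref{B}.

The endomorphism algebra of a simple CM abelian variety is a field. So Theorem \ref{A} follows from case (i).

\section{Proof of Theorem \ref{count}}\label{sec:count}

We attach a positive integer $n(p)$ to each $p\in\Sigma$. In case (i) it is the absolute value of the discriminant of the center of $\End J_p$. In case (ii) it is the least degree of an isogeny $A\to J_p$. It is invariant under $\Gal(\Qb/k)$. A quantity is called \emph{polynomially bounded} if it is at most $c_1n(p)^{c_2}$, with $c_1,c_2$ depending only on $\Sigma$.

There are constants $c_0,\rho>0$ such that
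\begin{equation}\label{orbit}
[k(p):k]\ge c_0\,n(p)^\rho\qquad(p\in\Sigma).
\end{equation}
In case (i) this is due to J.~Tsimerman \cite[Section 5]{ts}. In case (ii) it is the isogeny theorem of Masser and W\"ustholz; see \cite[Section 5]{orr}.

Let $E_0\subset\C^6$ be the lagrangian with $\tau=\sqrt{-1}\cdot 1_3$ in case (i). In case (ii) let it be the lagrangian given by a period matrix of $A$.

\begin{lem}\label{heights}
Let $p\in\Sigma$, and take an integral chart in which $\tau(p)$ lies in Siegel's fundamental domain.
\begin{itemize}
\item[(a)] We have $E_p=gE_0$, where $g\in\mathrm{GL}_6(\R)$ has algebraic entries of bounded degree and polynomially bounded height.
\item[(b)] The space $V'_{p,\R}$ has a basis of vectors in $V$ of polynomially bounded length.
\end{itemize}
\end{lem}

\begin{proof}
In case (i) the entries of $\tau(p)$ have bounded degree and polynomially bounded height, by \cite[Theorem 3.1]{pt}. For (a), let $g$ send $a_i$ to $\operatorname{Re}\omega_i$ and $b_i$ to $\operatorname{Im}\omega_i$. The lattice $V'_p$ is cut out by one linear equation whose coefficients are minors of $\tau(p)$. So (b) follows from Siegel's lemma.

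In case (ii), assertion (a) holds with $g$ rational, by \cite[Lemma 3.3]{orr}; see also \cite[Section 3]{dill}. Then $V'_{p,\Q}$ is the image under $\bigwedge^3g$ of a fixed rational subspace, which gives (b).
\end{proof}

By (a), only finitely many $p\in\Sigma$ have $n(p)$ below a given bound. We use the following form of the Pila--Wilkie theorem.

\begin{thm}[Habegger, Pila {\cite[Corollary 7.2]{hp}}]\label{HP}
Let $\mathcal Z\subset\R^a\times\R^b$ be definable, let $d\ge1$ and let $\epsilon>0$. There is a constant $c$ with the following property. Let $R\ge1$, and let $\Xi\subset\mathcal Z$ be a set of points whose first components have degree at most $d$ and height at most $R$. Assume that their second components take more than $cR^\epsilon$ values. Then there is a continuous definable path in $\mathcal Z$ whose first component is semi-algebraic, and whose second component is non-constant and starts at one of these values.
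\end{thm}

For each chart $\cU_i$ of Proposition \ref{charts}, consider the definable set
\[
\mathcal Z_i=\big\{((g,v),q)\in(\mathrm{GL}_6(\R)\times V_\R)\times\cU_i \;:\; E_q=gE_0,\ \ w(q)=\pair{v,\Omega_q}\big\}.
\]
Let $p\in\Sigma$ be such that $\kappa(C_p)$ has finite order. Every conjugate $q$ of $p$ over $k$ has the same property. Choose a chart $\cU_i$ in which $\tau(q)$ lies in the fundamental domain. By Proposition \ref{order} we can write
\[
N\beta(q)=\gamma+v',\qquad \gamma\in V,\quad v'\in V'_{q,\R}.
\]
By Lemma \ref{heights}(b) we may take $v'$ of polynomially bounded length. As $\beta$ is bounded, the rational vector $v=\gamma/N$ then has polynomially bounded height. Moreover $w(q)=\pair{\beta(q),\Omega_q}=\pair{v,\Omega_q}$. With $g$ as in Lemma \ref{heights}(a), we obtain a point $((g,v),q)$ of $\mathcal Z_i$.

Assume that $n(p)$ is large. By \eqref{orbit}, Theorem \ref{HP} applies to one of the sets $\mathcal Z_i$, for a sufficiently small fixed $\epsilon$. We get a path $((g(s),v(s)),q(s))$ in which $q(0)$ is a conjugate of $p$. Discard an initial segment on which $q$ is constant. Then $q$ is real analytic and non-constant on some interval $(0,s_0)$.

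Along the path, $\tau$ and $w$ are rational functions of $g$ and $v$. So they trace out a semi-algebraic arc, which lies in a complex algebraic curve. Complexifying $q$ near a point of $(0,s_0)$ gives a germ $\Delta$ as in Proposition \ref{AL}. Its Zariski closure is exceptional. This closure contains $q((0,s_0))$ by analytic continuation, and hence contains $q(0)$. Theorem \ref{count} is proved.

\section{Proof of Theorem \ref{class}}\label{sec:class}

Let $T$ be exceptional, and write $\MM=\MM_T$ and $\mm=\mm_T$. The theorem is the conjunction of the three lemmas below.

\begin{lem}\label{types}
One of the following holds.
\begin{itemize}
\item[(a)] $\MM$ is a special unitary group of signature $(2,1)$ over an imaginary quadratic field $K$ of endomorphisms, whose eigenspaces $H_\pm$ are isotropic.
\item[(b)] $\mm_\C\cong\mathfrak{sl}_2$, and $H_\Q=H'\oplus H''$, where $H''$ is a trivial representation and $H'_\C$ is a sum of $r\in\{2,3\}$ standard representations.
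\end{itemize}
In case {\rm(b)} the variety $T$ is a curve, and its jacobians have non-commutative endomorphism rings.
\end{lem}

\begin{proof}
Let $\mathfrak s$ be a simple ideal of $\mm_\C$ with $\mathfrak s^{-1,1}\ne0$. A simple subalgebra of $\mathfrak{sp}_6$ is $\mathfrak{sp}_6$, or $\mathfrak{sp}_4$ in its standard embedding, or $\mathfrak{sl}_3$ acting on $\C^3\oplus(\C^3)^\vee$, or $\mathfrak{sl}_2$. In the first two cases $\mathfrak s^{-1,1}$ contains elements of rank one, contrary to Lemma \ref{poly}. In the last case a generator of $\mathfrak s^{-1,1}$ has square zero. So $H_\C$ is a sum of trivial representations and $r$ standard ones, and $r\ge2$ by Lemma \ref{poly}.

In the three remaining cases the centralizer of $\mathfrak s$ is $\mathfrak{gl}_1$, $\mathfrak{so}_2\oplus\mathfrak{sl}_2$ and $\mathfrak{so}_3$, respectively. None of these contains a subalgebra acting on $H_\C$ in one of the three allowed ways. So $\mathfrak s$ is the only ideal of $\mm_\C$ acting in such a way, and it is defined over $\Q$. Any other $\Q$-simple ideal would be of type $(0,0)$, hence compact. Therefore $\mm_\C=\mathfrak s$.

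Suppose that $\mathfrak s=\mathfrak{sl}_3$. Its two irreducible summands $H_\pm$ are isotropic. They are stable under the Hodge cocharacter, which normalizes $\MM$. So $K=\End_\MM(H_\Q)$ is a quadratic algebra of Hodge endomorphisms on which the Rosati involution is non-trivial. By positivity it is an imaginary quadratic field, and (a) follows.

Suppose that $\mathfrak s=\mathfrak{sl}_2$. Then $Q_T$ is a curve. The central simple algebra $\End_\MM(H')$ has degree $r$. It preserves $E\cap H'_\C$, since this subspace is the image of $\mm^{1,-1}$. Hence it consists of Hodge endomorphisms.
\end{proof}

\begin{lem}\label{picard}
In case {\rm(a)}, all points of $T$ are Picard curves.
\end{lem}

\begin{proof}
Write $E=E_+\oplus E_-$ with $E_\pm\subset H_\pm$, where $E_+$ has rank two. The polarization gives a hermitian form $h$ of signature $(2,1)$ on $H_+$. Let $\BB$ be the ball of positive planes in $H_+$, and let $\Gamma\subset\MM(\Q)$ be the congruence subgroup of level $3$. The Picard modular surface $\cP=\Gamma\backslash\BB$ has a finite map to $\cA$, whose image is the closure of the image of $T$. The exact sequence $0\to E_+\to H_+\to E_-^\vee\to0$ shows that $\det E\cong E_-^{\otimes2}$ on $\cP$.

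Let $\mathcal D\subset\cP$ be the complement of the locus of jacobians of smooth quartics. On $\cP\setminus\mathcal D$ the form $\Phi$ is defined up to sign. Decompose it as
\[
\Phi=\Phi_0+\dots+\Phi_4,\qquad \Phi_m\in\Sym^{4-m}E_+\otimes E_-^{\otimes(m-2)} .
\]
We will show that $\Phi_1=\Phi_2=\Phi_4=0$. Then $\Phi=f(x_1,x_2)+l(x_1,x_2)x_3^3$ with $l$ linear, and the lemma follows from Theorem \ref{CP}.

\smallskip
\emph{Step 1: the degenerate fibers.}
Let $B_0$ be a very general hyperplane section of the Baily--Borel compactification of $\cP$. It is a complete curve in $\cP$ without CM points. It meets every one-dimensional component of $\mathcal D$, and it meets $\mathcal D$ only in smooth points of these components. Over a finite cover $B$ of $B_0$ we have a family $X\to B$ as in Section \ref{sec:ct}, whose general member lies in $T$. Note that $\lambda>0$.

As a representation of $\MM$, the primitive part of $V_\C$ is the sum of $\bigwedge^3H_+$, $\bigwedge^3H_-$ and two non-isomorphic irreducible pieces of dimension six. These two pieces are dual and complex conjugate to each other, and one of them contains $\bigwedge^3E$. As $U_T$ is rational and orthogonal to $\bigwedge^3E$, it contains neither. Hence Proposition \ref{ineq} applies to $X\to B$.

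Consider a stable fiber $C_0$ over a point of $B_0\cap\mathcal D$. It is not in $\overline{\mathcal H}$, so it is singular. Its elliptic tails are stable under $K$. If it had three elliptic components, then at least two would be tails. All three would then have CM by $K$, which is excluded. So $C_0=C_1\cup C_2$ with $C_i$ smooth of genus $i$, and the node is not a Weierstrass point of $C_2$. If $H^{1,0}(C_1)$ were equal to $E_-$, then $K$ would act by scalars on $H^{1,0}(C_2)$, and we would again have a CM point. Thus $H^{1,0}(C_1)\subset E_+$.

\smallskip
\emph{Step 2: extension over $\mathcal D$, and the vanishing of $\Phi_4$.}
At $C_0$, choose the basis of Section \ref{sec:pot} with $a_1,a_2,b_3\in H_+$ and $b_1,b_2,a_3\in H_-$. Then $\BB$ is given locally by
\[
\tau_{11}=\tau_{12}=\tau_{22}=\tau_{33}=0,
\]
and $\mathcal D$ by $t=\tau_{13}=0$. So $\BB$ lifts to the locus $u=0$ in the blow-up, and $C_0$ lies at $t=u=0$. By Lemma \ref{tail}, the polar part of $\Phi$ on $\BB$ is a multiple of $x_1^2x_2^2$ and so contributes only to $\Phi_0$. Moreover $\Phi_4$ is divisible by $t$.

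For $m\ge1$ the single-valued section $\Phi_m^2$ therefore extends near a smooth point of each one-dimensional component of $\mathcal D$. By Hartogs' theorem it extends to all of $\cP$.

On $B$ the section $\Phi_4^2$ of $E_-^{\otimes4}$ vanishes to total order at least $2\delta=6\lambda$. This line bundle has degree $2\lambda$, so $\Phi_4$ vanishes on $B$. Varying $B_0$, we find that $\Phi_4=0$.

\smallskip
\emph{Step 3: the vanishing of $\Phi_1$ and $\Phi_2$.}
For a positive vector $v\in H_+$, let $\BB_v\subset\BB$ be the disk where $v\in E_+$. Evaluate $\Phi_m^2$ at the linear form $h(\cdot,v)$ on $E_+$. This gives a holomorphic section $\phi_m(v)$ of $E_-^{\otimes(2m-4)}$ on $\BB_v$, invariant under the stabilizer $\Gamma_v$ of $v$.

Suppose that $v$ is $K$-rational and that $v^\perp$ is anisotropic over $K$. Then $\Gamma_v\backslash\BB_v$ is compact, and $E_-$ has positive degree on it. So $\phi_1(v)=0$, and $\phi_2(v)$ is a constant. Such $v$ are dense in the positive cone, by weak approximation at a prime inert in $K$. By continuity, both conclusions hold for all positive $v$.

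The constants $\phi_2(v)$ define a continuous $\Gamma$-invariant function on
\[
\{v: h(v,v)=1\}=\mathrm{SU}(2,1)/\mathrm{SU}(1,1).
\]
By Moore's ergodicity theorem \cite{mo}, the lattice $\Gamma$ has a dense orbit in this space. Thus the function is constant. Since $\phi_2(\zeta v)=\zeta^{-4}\phi_2(v)$ for $|\zeta|=1$, it is zero. At any point of $\BB$, the forms $h(\cdot,v)$ with $v\in E_+$ exhaust $E_+^\vee$. Hence $\Phi_1=\Phi_2=0$.
\end{proof}

\begin{lem}
Only finitely many exceptional curves are not contained in the Picard locus.
\end{lem}

\begin{proof}
We first show that finitely many Lie algebras occur. In the charts of Proposition \ref{charts}, consider the pairs $(p,\xi)$ as in Section \ref{sec:exc} such that $C_p$ is not a Picard curve and the fourth derivative of $w_\xi$ vanishes near $s=0$. They form a definable set. By Lemma \ref{poly}, each curve in the statement contains $\Delta_\xi$ for such a pair.

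Conversely, for any such pair the Zariski closure $T$ of $\Delta_\xi$ is exceptional, by Proposition \ref{AL}. By Lemmas \ref{types} and \ref{picard} it is of type (b). Then $\mm^{-1,1}=\C\xi$ at $p$, so $\mm_\C$ is spanned by $\xi$, $\bar\xi$ and $[\xi,\bar\xi]$. This span depends definably on $(p,\xi)$ and is always defined over $\Q$. A countable definable set is finite. So only finitely many $\mm\subset\mathfrak{sp}_6(\Q)$ occur, and we may fix one of them.

If $r=3$, then $H_\C=\C^2\otimes\C^3$, and $Q_T$ consists of the subspaces $\ell\otimes\C^3$ with $\ell$ a line. So $\mm$ determines the closure of the image of $T$ in $\cA$, and there are at most two curves $T$.

Let $r=2$. Then $Q_T$ consists of the subspaces $(\ell\otimes\C^2)\oplus\ell''$, for a fixed line $\ell''\subset H''_\C$. The group $\MM\times\mathrm{SL}(H'')$ defines a finite map $B'\times B''\to\cA$ from a product of two Shimura curves. Put $R=(B'\times B'')\times_\cA S$. Each of our curves $T$ is the image of a component of a fiber of $R\to B''$.

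Let $V_6\subset\bigwedge^2H'\otimes H''$ be the isotypic component of $V_\Q$ for the three-dimensional representation of $\mm$. Then $V_{6,\C}=\Sym^2\C^2\otimes H''_\C$, and this space contains $\bigwedge^3E=\ell^2\otimes\ell''$. A real subrepresentation of $V_6$ corresponds to a real subspace of $H''$, and no non-zero real subspace is orthogonal to $\ell''$. So $U_T$ has zero component in $V_6$. In other words, the $V_6$-component of the class of $\nu$ vanishes on $T$.

Suppose that there are infinitely many $T$. Then infinitely many come from one component $R_0$ of $R$. After Stein factorization and removal of finitely many fibers, $R_0\to B''$ becomes a topological fibration with connected fibers. The $V_6$-component of the class of $\nu$ vanishes on one of these fibers, and the monodromy of that fiber has no invariants in $V_6$. By the inflation-restriction sequence, this component vanishes on $R_0$.

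Hence the closure of the image of $R_0$ in $S$ is an exceptional surface with monodromy group $\MM\times\mathrm{SL}(H'')$. This contradicts Lemma \ref{types}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{an} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem{bbkt} B.~Bakker, Y.~Brunebarbe, B.~Klingler, J.~Tsimerman, \emph{Definability of mixed period maps}, arXiv:2006.12403.

\bibitem{bs} A.~Beauville, C.~Schoen, \emph{A non-hyperelliptic curve with torsion Ceresa cycle modulo algebraic equivalence}, arXiv:2106.08390.

\bibitem{bl1} S.~Bloch, \emph{Torsion algebraic cycles and a theorem of Roitman}, Compositio Math. 39 (1979).

\bibitem{bl2} S.~Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).

\bibitem{bp} P.~Brosnan, G.~Pearlstein, \emph{On the algebraicity of the zero locus of an admissible normal function}, Compos. Math. 149 (2013).

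\bibitem{bst} J.~Buhler, C.~Schoen, J.~Top, \emph{Cycles, $L$-functions and triple products of elliptic curves}, J. Reine Angew. Math. 492 (1997).

\bibitem{ce} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983).

\bibitem{ch} K.~C.~T.~Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, arXiv:2101.10968.

\bibitem{cp} A.~Collino, G.~P.~Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995).

\bibitem{de} H.~Deng, \emph{A two-parameter family of genus three curves with generic Hodge group and torsion Ceresa normal function}, arXiv:2612.39498.

\bibitem{dill} G.~A.~Dill, \emph{Unlikely intersections between isogeny orbits and curves}, arXiv:1801.05701.

\bibitem{fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{gk} Z.~Gao, B.~Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, arXiv:2101.10938.

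\bibitem{gz} Z.~Gao, S.~Zhang, \emph{Heights and periods of algebraic cycles in families}, arXiv:2407.01304.

\bibitem{hp} P.~Habegger, J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{hain} R.~Hain, \emph{The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, arXiv:2408.07809.

\bibitem{ha} B.~Harris, \emph{Homological versus algebraic equivalence in a Jacobian}, Proc. Nat. Acad. Sci. USA 80 (1983).

\bibitem{hm} J.~Harris, I.~Morrison, \emph{Moduli of curves}, Graduate Texts in Math. 187, Springer, 1998.

\bibitem{dj} R.~de Jong, \emph{On the height of Gross--Schoen cycles in genus three}, Res. Number Theory 4 (2018).

\bibitem{kt} M.~Kerr, S.~Tayou, \emph{On the torsion locus of the Ceresa normal function}, arXiv:2406.19366.

\bibitem{ki} K.~Kimura, \emph{On modified diagonal cycles in the triple products of Fermat quotients}, Math. Z. 235 (2000).

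\bibitem{ls} J.~Laga, A.~Shnidman, \emph{Vanishing criteria for Ceresa cycles}, arXiv:2406.03891.

\bibitem{mo} C.~C.~Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. 88 (1966).

\bibitem{orr} M.~Orr, \emph{Families of abelian varieties with many isogenous fibres}, J. Reine Angew. Math. 705 (2015); corrected version, including Proposition 4.A, at arXiv:1209.3653.

\bibitem{pt} J.~Pila, J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for the moduli space of abelian surfaces}, Compos. Math. 149 (2013).

\bibitem{ss} A.~Shnidman, N.~Sweeting, \emph{Griffiths non-vanishing in families of triple products of curves}, arXiv:2612.00332.

\bibitem{ts} J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. 187 (2018).

\bibitem{wi} J.-P.~Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. Reine Angew. Math. 553 (2002).

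\bibitem{ya} K.~Yamaki, \emph{Graph invariants and the positivity of the height of the Gross--Schoen cycle for some curves}, Manuscripta Math. 131 (2010).

\bibitem{zh} S.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
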